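\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[3]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ta}{\theta}
\newcommand{\s}{\sigma}
\newcommand{\ft}{\widehat}
\newcommand{\cj}{\overline}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\numberwithin{equation}{section}

\title[Small data blow-up for quadratic and cubic NLS]
{Small data blow-up for quadratic and cubic nonlinear Schr\"odinger equations}
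\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the nonlinear Schr\"odinger equation on $\R^d$ with the nonlinearity $u^p$, where $p \ge 2$ is an integer.
We prove that all small Schwartz data give global solutions if and only if $p>1+\frac 2d$.
In particular, arbitrarily small Gaussians blow up in finite time for $u^2$ on $\R$ and $\R^2$ and for $u^3$ on $\R$.
We also find the asymptotics of the shortest lifespan among the phase rotations of a nonnegative profile, including the constant.
The proof bounds high iterated terms from below at imaginary times, where they do not oscillate, and returns to real times by subharmonicity.
It applies as well to fractional equations with a derivative in the nonlinearity.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We study small solutions to the Cauchy problem for the nonlinear Schr\"odinger equation (NLS)
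\begin{equation}
\left\{
\begin{aligned}
& i \dt u + \Delta u + u^p = 0, \\
& u|_{t=0} = \phi,
\end{aligned}
\right.
\label{NLS}
\end{equation}
where $p \ge 2$ is an integer and $u$ is a complex-valued function of $(t,x) \in \R \times \R^d$.
Any nonzero complex coefficient in front of $u^p$ can be absorbed into $u$.
Our aim is to find all pairs $(d,p)$ for which small, smooth and localized data always give global solutions.

The problem is locally well-posed in $H^s(\R^d)$ for $s>\frac d2$.
Let $T_+(\phi) \in (0,\infty]$ be the maximal forward time of existence.
If it is finite, then $\|u(t)\|_{L^\infty}$ is unbounded as $t \to T_+(\phi)$.
Since \eqref{NLS} is not gauge invariant, the phase of the datum matters, and we set
\begin{equation}
T_\phi(\eps) := \min_{\ta \in \R} T_+(\eps e^{i\ta} \phi)
\label{defT}
\end{equation}
for $\eps>0$.
The minimum exists because $T_+$ is lower semicontinuous.

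\subsection{The Schr\"odinger equation}

By the work of Strauss \cite{Str81}, small localized data give global solutions when
$p>\frac{d+2+\sqrt{d^2+12d+4}}{2d}$.
For integer $p$, this leaves four pairs.
Global existence for $(d,p)=(3,2)$ was proved by Hayashi and Naumkin \cite{HN00}; see also Germain, Masmoudi, and Shatah \cite{GMS09}.
The other three pairs,
\begin{equation}
(d,p) = (1,2), \ (1,3), \ (2,2),
\label{pairs}
\end{equation}
are those with $p \le 1+\frac 2d$.

For these pairs, the oscillation of $u^p$ leads to several existence results.
Moriyama, Tonegawa, and Tsutsumi \cite{MTT03} constructed scattering solutions for $(1,3)$ and $(2,2)$ from suitable final states.
For $(1,3)$, Hayashi and Naumkin \cite{HN15} obtained global solutions under a condition on the low frequencies of the datum,
and Murphy and Pusateri \cite{MP17} proved that solutions of size $\eps$ exist up to time $\exp(c\eps^{-2})$.
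On $\R^2$, global existence holds if the quadratic term behaves like a derivative at low frequencies \cite{GMS12}.
To our knowledge, it has remained open in each of the cases \eqref{pairs} whether all small Schwartz data give global solutions to \eqref{NLS}.

Blow-up is known for the non-oscillating nonlinearity $|u|^p$.
It was proved for small data by Ikeda and Wakasugi \cite{IW13} when $p \le 1+\frac 2d$,
and for small, slowly decaying data by Ikeda and Inui \cite{II15} when $p<1+\frac 4d$.
Their test function method relies on the sign of $|u|^p$, which has no counterpart for $u^p$.

Our main result settles the three open cases.

\begin{theorem}
\label{thm:main}
Let $(d,p)$ be one of the pairs \eqref{pairs}.
Let $\phi \in \Sc(\R^d)$ be nonnegative with $M := \int \phi \, dx>0$.
Then $T_\phi(\eps)<\infty$ for every $\eps>0$.
Moreover, as $\eps \to 0$,
\begin{align*}
\eps M \log T_\phi(\eps) &\to 8\pi && \text{if } (d,p)=(2,2), \\
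(\eps M)^2 \log T_\phi(\eps) &\to 2\sqrt 3 \, \pi && \text{if } (d,p)=(1,3), \\
(\eps M)^2 \, T_\phi(\eps) &\to K_* && \text{if } (d,p)=(1,2),
\end{align*}
where $K_* \in [\pi,4\pi]$ is the absolute constant defined in \eqref{Kstar}.
\end{theorem}

In particular, the order of the existence time in \cite{MP17} is optimal for $u^3$.
The next theorem treats general profiles and general exponents.
We write $G_a(x) := (4\pi a)^{-\frac d2} e^{-\frac{|x|^2}{4a}}$.

\begin{theorem}
\label{thm:all}
Let $d \ge 1$, $p \ge 2$, and $s>\frac d2$.
\begin{enumerate}
\item[(i)]
Let $p \le 1+\frac 2d$, and let $\psi \in \Sc(\R^d)$ be arbitrary.
For almost every $w \in \C$, the profile $\phi = \psi + w G_1$ satisfies $T_\phi(\eps)<\infty$ for all $\eps>0$.

\item[(ii)]
Let $p>1+\frac 2d$.
There is $c>0$ such that $T_+(\phi)=\infty$ for all $\phi \in \Sc(\R^d)$ with $\|\phi\|_{W^{d+1,1}}<c$.

\item[(iii)]
For all $d$ and $p$, there is $\phi \in \Sc(\R^d)$ with $T_+(\phi)<\infty$.
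If $p<1+\frac 4d$, then $\phi$ can be taken arbitrarily small in $H^s(\R^d)$.
\end{enumerate}
\end{theorem}

Apart from the choice of the norm, part (ii) is contained in \cite{Str81,HN00}.
We include it because it follows at once from our estimates.
The threshold $1+\frac 2d$ is thus the same as the one found by Fujita \cite{Fuj66} and Hayakawa \cite{Hay73} for the heat equation
\begin{equation}
\dt v = \Delta v + v^p.
\label{heat}
\end{equation}

Our argument shares one idea with the method by which Kondo and Okamoto \cite{KO26}, building on Nakanishi and Wang \cite{NW25}, proved norm inflation with infinite loss of regularity.
For a nonlinearity that does not contain $\cj u$, they expand the solution into iterated terms $u^{(k)}$.
They then use a spectrum on one side of the origin to bound $u^{(k)}$ from below for an arbitrarily large $k$.
We also bound high iterated terms from below, with the datum fixed and $k \to \infty$.
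If the solutions with data $z\phi$ exist up to a given time for all $|z|=\eps$, then $\sum_k z^k u^{(k)}$ converges for $|z|<\eps$.
Hence a lower bound for the exponential growth rate of $u^{(k)}$ forces blow-up.

In \cite{KO26}, the time is so short that the relevant phases are almost constant.
Here the time may be exponentially long, and we have no direct control of the cancellations in $u^{(k)}$.
However, each $u^{(k)}$ extends holomorphically to a half-plane of complex times, whose central ray corresponds to \eqref{heat}.
On that ray, all contributions are positive.
The Poisson inequality then carries the lower bound to the boundary of the half-plane; see Proposition \ref{prop:transfer}.
For the opposite bound, we dominate the iterated terms of \eqref{NLS} by those of \eqref{heat} with Gaussian data; see Proposition \ref{prop:dom}.

\begin{remark}
\rm
\begin{enumerate}
\item[(i)]
The study of \eqref{heat} in complex time goes back to Masuda \cite{Mas84}.
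See \cite{COS16,TLJO22,FS24} for its relation to \eqref{NLS} on a circle or an interval.
On the circle, Jaquette \cite{Jaq24} proved blow-up for large data with one-sided spectrum.
For power series expansions in the study of ill-posedness, see also \cite{BT06,Kis19}.
The use of subharmonicity to control a radius of convergence is a classical idea of Hartogs.

\item[(ii)]
Our argument does not identify the minimizing phase in \eqref{defT} or describe the singularity.
It does not apply to nonlinearities containing $\cj u$.
\end{enumerate}
\end{remark}

\subsection{Fractional equations}

Let $D^\al$ be the Fourier multiplier with symbol $|\xi|^\al$.
We also treat
\begin{equation}
\left\{
\begin{aligned}
& \dt u + i D^\al u = i u^{p-1} D^\be u, \\
& u|_{t=0} = \phi
\end{aligned}
\right.
\label{fNLS}
\end{equation}
in $H^s(\R^d)$, under one of the following assumptions:
\begin{enumerate}
\item[(A)] $d \ge 1$, $p \ge 2$, $\al>0$, $\be=0$, and $s>\frac d2$.
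\item[(B)] $d=1$, $p=2$, $\al>1$, $0<\be \le \frac{\al-1}2$, and $s>\max(\be+\frac 12, \frac \al4)$.
\end{enumerate}
The case $\al=2$ of (A) is \eqref{NLS}.
In case (B), replacing $u$ by $-iu$ gives the equation of \cite{KO26}.
That paper proves local well-posedness under (B), and ill-posedness for all other $\al,\be>0$.

We define $T_+$ and $T_\phi$ for \eqref{fNLS} as before, and set
\[
\ga := 1 - \frac{\be + d(p-1)}{\al}.
\]

\begin{theorem}
\label{thm:frac}
Assume {\rm (A)} or {\rm (B)}, and let $\ga \ge 0$.
Let $\phi \in \Sc(\R^d)$ satisfy $\ft\phi \ge 0$ and $\ft\phi(0)>0$.
Then $T_\phi(\eps)<\infty$ for every $\eps>0$.
Moreover, for $0<\eps \ll 1$,
\[
T_\phi(\eps) \le
\begin{cases}
C \eps^{-\frac{p-1}\ga} \log \frac 1\eps & \text{if } \ga>0, \\
\exp (C \eps^{1-p}) & \text{if } \ga=0.
\end{cases}
\]
\end{theorem}

In case (A), the condition $\ga \ge 0$ reads $p \le 1+\frac \al d$.
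In case (B), we always have $\ga>0$.
Thus small Schwartz data blow up in the whole range in which the equation of \cite{KO26} is locally well-posed with $\be>0$.

\subsection{Notations}

We use $\ft f(\xi) = \int_{\R^d} f(x) e^{-ix\cdot\xi} dx$ and write $f^{\ast(n)}$ for the $n$-fold convolution of $f$.
The notation $A \les B$ means $A \le CB$.
Constants may depend on $d,p,\al,\be,s$, and on the profile $\phi$ unless its norm is displayed.
They do not depend on the order $k$ of an iterated term unless this is indicated.
By the reverse Fatou lemma we mean the inequality $\limsup \int f_n \le \int \limsup f_n$ for functions with a common integrable upper bound.

\subsection{Organization of the paper}

Section \ref{sec:iter} introduces the iterated terms in complex time and compares their growth at real and imaginary times.
In Section \ref{sec:frac}, we bound them from below and prove Theorem \ref{thm:frac}.
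In Section \ref{sec:NLS}, we bound them from above and prove Theorems \ref{thm:main} and \ref{thm:all}.
Appendix \ref{app:heat} contains the estimates for \eqref{heat} that give the exact constants.

\section{Iterated terms in complex time}
\label{sec:iter}

Throughout this section, we assume (A) or (B).

\subsection{The radius of convergence}

We use local well-posedness in the following form.

\begin{theorem}
\label{thm:LWP}
For every $r>0$, there is $t_r>0$ with the following property.
For $\|\phi\|_{H^s}<r$, the Picard approximations for the integral form of \eqref{fNLS} converge in $C([0,t_r];H^s)$, uniformly in $\phi$, to a solution of norm $O(r)$.
The solution is unique in the space in which the contraction is performed.
\end{theorem}

In case (A), this holds because $H^s$ is an algebra.
In case (B), it is Theorem A.1 in \cite{KO26} together with its proof.
The Picard approximations are polynomials in $\phi$, so the local solution is holomorphic in $\phi$.
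By iterating the theorem, we see that $\{\phi \in H^s \mid T_+(\phi)>\tau\}$ is open,
and that the solution map is holomorphic from this set to $C([0,\tau];H^s)$.
Moreover, $\|u(t)\|_{H^s} \to \infty$ as $t \to T_+(\phi)$ if this time is finite.

Let $\phi \in \Sc(\R^d)$.
For $\zeta \in \C$ with $\Re \zeta \ge 0$, set $u^{(1)}(\zeta) := e^{-\zeta D^\al}\phi$ and
\begin{equation}
u^{(k)}(\zeta) := \sum_{\substack{k_1,\dots,k_p \in \N \\ k_1+\dots+k_p=k}}
\int_0^\zeta e^{-(\zeta-\zeta')D^\al}
\big( u^{(k_1)} \cdots u^{(k_{p-1})} D^\be u^{(k_p)} \big)(\zeta') \, d\zeta'
\label{defuk}
\end{equation}
for $k \ge 2$, where $\N=\{1,2,\dots\}$ and the integral is taken along the segment.
These terms vanish unless $k=1+n(p-1)$ for an integer $n \ge 0$.
Write $\zeta'=\ta\zeta$ with $0 \le \ta \le 1$.
By induction, for every $m$, the map $\zeta \mapsto u^{(k)}(\zeta) \in H^m$ is continuous for $\Re\zeta \ge 0$ and holomorphic for $\Re \zeta>0$, and
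\begin{equation}
\|u^{(k)}(\zeta)\|_{H^m} \le C_{k,m} (1+|\zeta|)^{k-1}.
\label{poly}
\end{equation}

The formal series $v=\sum_k z^k u^{(k)}$ solves
\begin{equation}
\partial_\zeta v + D^\al v = v^{p-1} D^\be v, \qquad v(0)=z\phi.
\label{cplx}
\end{equation}
This equation is parabolic for $\zeta=t>0$, and it is \eqref{fNLS} for $\zeta=it$.
Since $H^{s-\be}$ is an algebra, we may compare coefficients in the integral equation.
This shows that $u^{(k)}(it)$ is the $k$-th Taylor coefficient at $z=0$ of the solution to \eqref{fNLS} with datum $z\phi$.

\begin{definition}
For $\Re \zeta \ge 0$, we set
\begin{gather*}
h_k(\zeta) := \frac 1k \log \sup_{0 \le \ta \le 1} \|u^{(k)}(\ta\zeta)\|_{L^\infty}, \\
h(\zeta) := \limsup_{k \to \infty} h_k(\zeta),
\qquad
R(\zeta) := e^{-h(\zeta)} \in [0,\infty].
\end{gather*}
We write $h_\phi$ and $R_\phi$ when the profile has to be specified.
\end{definition}

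Thus $R(\zeta)$ is the radius of convergence of the series in $L^\infty([0,\zeta] \times \R^d)$.
It is non-increasing along each ray from the origin.

\begin{lemma}
\label{lem:radius}
Let $\phi \in \Sc(\R^d)$ and $\tau,\eps>0$.
\begin{enumerate}
\item[(i)]
We have $h_k(i\tau) \le C \log(2+\tau)$, where $C$ is uniform for $\phi$ in bounded subsets of $H^s$.

\item[(ii)]
If $T_\phi(\eps)>\tau$, then $R(i\tau) \ge \eps$.

\item[(iii)]
Assume {\rm (A)}.
If $|z|<R(\zeta)$, then $\sum_k z^k u^{(k)}$ converges in $C([0,\zeta];H^s)$ to a solution of \eqref{cplx} on the segment $[0,\zeta]$.
In particular, $R(i\tau)>\eps$ implies $T_\phi(\eps)>\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i)
Theorem \ref{thm:LWP} with $r=2$ and Cauchy's inequality give
\[
\|u^{(k)}(it)\|_{L^\infty} \les \|\phi\|_{H^s}^k
\]
for $0 \le t \le t_2$.
The iterated terms of the profile $\lambda^{\frac{\al-\be}{p-1}}\phi(\lambda x)$ are
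$\lambda^{\frac{\al-\be}{p-1}} u^{(k)}(\lambda^\al \zeta, \lambda x)$,
and its $H^s$ norm grows at most like a power of $\lambda \ge 1$.
We apply the bound to this profile with $\lambda^\al = 1+\tau/t_2$.

(ii)
Let $T'$ be the minimum of $T_+(z\phi)$ over the disc $|z| \le \eps$, and suppose that $T'<T_\phi(\eps)$.
For $t<T'$, the solution at time $t$ is holomorphic in $z$ near the closed disc.
By the maximum principle, its $H^s$ norm is at most the maximum of the norms over $|z|=\eps$ and $0 \le t \le T'$, which is finite.
This contradicts the blow-up at time $T'$ for some $z$ in the disc.
Hence $T'=T_\phi(\eps)>\tau$.
The solution is therefore holomorphic on the disc with values in $C([0,\tau];H^s)$, and its Taylor series converges there.

(iii)
The sum $S := \sum_k |z|^k e^{k h_k(\zeta)}$ is finite.
Set
\[
Y_n(\ta) := \sum_{k \le n} |z|^k \sup_{0 \le \ta' \le \ta} \|u^{(k)}(\ta'\zeta)\|_{H^s}.
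\]
The product estimate
$\|f_1 \cdots f_p\|_{H^s} \les \sum_j \|f_j\|_{H^s} \prod_{l \ne j} \|f_l\|_{L^\infty}$
and \eqref{defuk} yield
\[
Y_n(\ta) \le |z| \|\phi\|_{H^s} + C |\zeta| S^{p-1} \int_0^\ta Y_n(\ta') \, d\ta'.
\]
By Gronwall's inequality, $Y_n(1)$ is bounded independently of $n$.
The series thus converges absolutely in $C([0,\zeta];H^s)$, and summing \eqref{defuk} gives the integral equation.
\end{proof}

\subsection{From parabolic to dispersive times}

The following proposition is the central step of the paper.

\begin{proposition}
\label{prop:transfer}
Let $\phi \in \Sc(\R^d)$, and assume that $\phi$ or $\ft\phi$ is real-valued.
Then, for every $t>0$,
\begin{equation}
h(t) \le \frac 2\pi \int_0^\infty \frac{h(it\s)}{1+\s^2} \, d\s.
\label{transfer}
\end{equation}
\end{proposition}

\begin{proof}
If $f$ is bounded and continuous on $\{\Re\zeta \ge 0\}$ and holomorphic in the interior, then
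\begin{equation}
\log |f(t)| \le \frac 1\pi \int_\R \frac{\log |f(it\s)|}{1+\s^2} \, d\s;
\label{poisson}
\end{equation}
see \cite[Chapter II]{Gar81}.
Equality holds for $f(\zeta)=(1+\zeta)^{-1}$.
Fix $k$, $\ta \in [0,1]$, and $x \in \R^d$.
By \eqref{poly}, the inequality \eqref{poisson} applies to $(1+\zeta)^{-k} u^{(k)}(\ta\zeta,x)$, and hence it also holds for $u^{(k)}(\ta\zeta,x)$.
Taking the supremum over $\ta$ and $x$, we obtain
\[
h_k(t) \le \frac 1\pi \int_\R \frac{h_k(it\s)}{1+\s^2} \, d\s.
\]
By \eqref{defuk}, the complex conjugate of $u^{(k)}(\zeta,x)$ is $u^{(k)}(\cj\zeta,x)$ if $\phi$ is real,
and $u^{(k)}(\cj\zeta,-x)$ if $\ft\phi$ is real.
In both cases, the integrand is even in $\s$.
Lemma \ref{lem:radius} (i) gives an integrable upper bound independent of $k$.
The reverse Fatou lemma now yields \eqref{transfer}.
\end{proof}

\section{Blow-up for fractional equations}
\label{sec:frac}

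This section is devoted to Theorem \ref{thm:frac}.
We assume (A) or (B), and fix $\phi \in \Sc(\R^d)$ with $\ft\phi \ge 0$ and $\ft\phi(0)>0$.

\begin{proposition}
\label{prop:low}
For $t \gg 1$, we have $R(t)^{p-1} \les t^{-\ga}$, whatever the sign of $\ga$.
If $\ga=0$, then $R(t)^{p-1} \les (\log t)^{-1}$.
\end{proposition}

For $t \ge 0$, the Fourier transforms of all $u^{(k)}(t)$ are nonnegative continuous functions.
Given $z>0$, set
\[
V(t,\xi) := \sum_{k=1}^\infty z^k \ft{u^{(k)}}(t,\xi) \in [0,\infty].
\]
By \eqref{defuk} and Tonelli's theorem,
\begin{equation}
e^{t|\xi|^\al} V(t,\xi)
= z \ft\phi(\xi)
+ c_0 \int_0^t e^{t'|\xi|^\al} \big( V^{\ast(p-1)} \ast (|\cdot|^\be V) \big)(t',\xi) \, dt',
\label{Veq}
\end{equation}
where $c_0=(2\pi)^{-d(p-1)}$.
For $N>0$, set
\[
a(N) := \inf_{|\xi| \le N} e^{N^{-\al}|\xi|^\al} V(N^{-\al},\xi).
\]
The right-hand side of \eqref{Veq} is non-decreasing in $t$, so
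\begin{equation}
V(t,\xi) \ge e^{-tN^\al} a(N)
\quad \text{for } t \ge N^{-\al} \text{ and } |\xi| \le N.
\label{Vlow}
\end{equation}

The next lemma follows the frequencies generated by a ball in a half-space.
The recursion in its proof is of the type used by Montgomery-Smith \cite{MS01} for a model of the Navier--Stokes equations.

\begin{lemma}
\label{lem:cascade}
If $0<z<R(2N^{-\al})$, then $N^{-\al\ga} a(N)^{p-1} \les 1$.
\end{lemma}

\begin{proof}
The assumption implies that
\begin{equation}
\int V(2N^{-\al},\xi) \, d\xi = (2\pi)^d \sum_k z^k u^{(k)}(2N^{-\al},0)<\infty.
\label{finite}
\end{equation}
Let $B_0$ be the ball with center $(\frac 34 N,0,\dots,0)$ and radius $\frac N4$, and let $B_j := p^j B_0$.
The sum of $p$ points of $B_j$ lies in $B_{j+1}$, and $\frac N2 \le |\xi| \le p^j N$ on $B_j$.
By \eqref{Veq}, the quantities $I_j(t) := \int_{B_j} V(t,\xi) \, d\xi$ satisfy
\begin{equation}
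I_{j+1}(t) \ges N^\be \int_0^t e^{-(t-t')(p^{j+1}N)^\al} I_j(t')^p \, dt'.
\label{Ij}
\end{equation}
Set $\tau_j := (2-p^{-\al j})N^{-\al}$, and let $\mu_j$ be the infimum of $I_j$ on $[\tau_j,2N^{-\al}]$.
For $t \in [\tau_{j+1},2N^{-\al}]$, we restrict the integral in \eqref{Ij} to $t-t' \le \tau_{j+1}-\tau_j$.
The exponential is then at least $e^{-p^\al}$, and we obtain
\[
\mu_{j+1} \ge c N^{\be-\al} p^{-\al j} \mu_j^p
\]
with a constant $c>0$.
Consequently, the numbers
\[
\nu_j := (cN^{\be-\al})^{\frac 1{p-1}} \, p^{-\frac{\al j}{p-1} - \frac{\al}{(p-1)^2}} \mu_j
\]
satisfy $\nu_{j+1} \ge \nu_j^p$.
They are bounded by \eqref{finite}, so $\nu_0 \le 1$.
Since $\mu_0 \ges N^d a(N)$ by \eqref{Vlow}, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:low}]
Choose $N_0>0$ such that $\ft\phi \ge \frac 12 \ft\phi(0)$ on $\{|\xi| \le N_0\}$.
By \eqref{Veq}, we have $a(N) \ges z$ for $N \le N_0$.
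The first assertion follows from Lemma \ref{lem:cascade} with $2N^{-\al}=t$.

Let $\ga=0$.
For $|\xi| \le \frac N2$, we use \eqref{Veq} between the times $N^{-\al}$ and $2^\al N^{-\al}$.
In the convolution, we restrict $p-1$ of the frequencies, including the one that carries $|\cdot|^\be$, to the ball of radius $\frac N{2p}$ about the origin.
The remaining frequency has modulus at most $N$.
Hence \eqref{Vlow} gives
\begin{equation}
a(N/2) \ge a(N) + c N^{-\al+\be+d(p-1)} a(N)^p = a(N) + c \, a(N)^p.
\label{acc}
\end{equation}
Let $0<z<R(t)$, and let $J$ be the largest integer with $2(2^{-J}N_0)^{-\al} \le t$.
By Lemma \ref{lem:cascade}, we have $a_j := a(2^{-j}N_0) \les 1$ for $0 \le j \le J$.
Then \eqref{acc} implies $a_{j+1}^{1-p} \le a_j^{1-p} - c'$ for $0 \le j<J$ and some $c'>0$.
Therefore $\log t \les J \les a_0^{1-p} \les z^{1-p}$, which is the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frac}]
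Let $\tau \gg 1$ and $t := \tau/\log\tau$.
We split the integral in \eqref{transfer} at $\s=\log\tau$.
Using monotonicity on the first part and Lemma \ref{lem:radius} (i) on the second, we get
\[
h(t) \le \max(h(i\tau),0) + C \int_{\log\tau}^\infty \frac{\log(2+t\s)}{\s^2} \, d\s
\le \max(h(i\tau),0) + C.
\]
Since $h(t) \to \infty$ by Proposition \ref{prop:low}, this means that $R(i\tau) \les R(t)$.
Thus
\[
R(i\tau)^{p-1} \les
\begin{cases}
(\tau^{-1}\log\tau)^\ga & \text{if } \ga>0, \\
(\log\tau)^{-1} & \text{if } \ga=0.
\end{cases}
\]
By Lemma \ref{lem:radius} (ii), we have $\eps \le R(i\tau)$ for all $\tau<T_\phi(\eps)$.
This proves that $T_\phi(\eps)$ is finite and gives the stated bounds.
\end{proof}

\section{Sharp lifespan for the Schr\"odinger equation}
\label{sec:NLS}

From now on, $\al=2$ and $\be=0$, so that $\ga=1-\frac{d(p-1)}2$.
For the pairs \eqref{pairs} and $t \ge 2$, set
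\[
\rho(t) :=
\begin{cases}
8\pi/\log t & \text{if } (d,p)=(2,2), \\
(2\sqrt 3 \, \pi/\log t)^{\frac 12} & \text{if } (d,p)=(1,3), \\
(K_*/t)^{\frac 12} & \text{if } (d,p)=(1,2).
\end{cases}
\]
The following proposition concerns only nonnegative solutions of \eqref{heat}.
It is proved in Appendix \ref{app:heat}.

\begin{proposition}
\label{prop:heat}
Let $a>0$, and let $\phi \in \Sc(\R^d)$ be nonnegative with $\int \phi \, dx=1$.
For the pairs \eqref{pairs}, we have
\begin{equation}
\limsup_{t \to \infty} \frac{R_\phi(t)}{\rho(t)} \le 1 \le \liminf_{t \to \infty} \frac{R_{G_a}(t)}{\rho(t)}.
\label{heatR}
\end{equation}
If $p>1+\frac 2d$, then $\inf_{t>0} R_{G_a}(t)>0$.
\end{proposition}

Proposition \ref{prop:transfer} bounds the radius at dispersive times from above.
The next proposition bounds it from below.

\begin{proposition}
\label{prop:dom}
Let $\phi \in \Sc(\R^d) \setminus \{0\}$.
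For all $\tau>0$, we have
\begin{equation}
R_\phi(i\tau) \ges \|\phi\|_{W^{d+1,1}}^{-1} R_{G_1}(\tau).
\label{dom1}
\end{equation}
Moreover, for every $\eta>0$, there is $a>0$ such that, for all $\tau>0$,
\begin{equation}
R_\phi(i\tau) \ge (1-\eta) \|\phi\|_{L^1}^{-1} R_{G_a}(\tau).
\label{dom2}
\end{equation}
\end{proposition}

We need two lemmas.
For a real symmetric positive semidefinite $k \times k$ matrix $q$, set
$\Delta_q := \sum_{j,l} q_{jl} \nabla_{x_j} \cdot \nabla_{x_l}$ on $(\R^d)^k$.

\begin{lemma}
\label{lem:rep}
Let $k=1+n(p-1)$.
There is a finite positive measure $m_k$ on the set of such matrices, independent of $\phi$, such that
\begin{equation}
u^{(k)}(\zeta,x) = \zeta^n \int \big( e^{\zeta\Delta_q} \phi^{\otimes k} \big)(x,\dots,x) \, dm_k(q)
\label{rep}
\end{equation}
for $\Re\zeta \ge 0$.
\end{lemma}

\begin{proof}
Let $m_1$ be the unit mass at $q=1$, and argue by induction.
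A product of $p$ expressions of the form \eqref{rep} corresponds to a block diagonal matrix $q_1 \oplus \dots \oplus q_p$.
Moreover, $\Delta [F(x,\dots,x)] = (\Delta_E F)(x,\dots,x)$, where all entries of $E$ equal $1$.
Hence \eqref{defuk} with $\zeta'=\ta\zeta$ gives \eqref{rep}, where $m_k$ is the sum over $k_1,\dots,k_p$ of the images of
$d\ta \, dm_{k_1} \cdots dm_{k_p}$ under the map
\[
(\ta,q_1,\dots,q_p) \mapsto \ta (q_1 \oplus \dots \oplus q_p) + (1-\ta) E,
\qquad 0 \le \ta \le 1.
\qedhere
\]
\end{proof}

The second lemma is a decomposition into Gaussian wave packets, as in Feichtinger's algebra \cite{Fei81}.
We need to keep track of its constant.

\begin{lemma}
\label{lem:atom}
Let $\phi \in \Sc(\R^d)$ and $0<b \le 1$.
There is a finite complex measure $\mu_b$ on $\R^d \times \R^d$ such that
\[
\phi(x) = \int e^{ix\cdot\omega} G_b(x-y) \, d\mu_b(y,\omega).
\]
Its total variation satisfies $\|\mu_b\| \les \|\phi\|_{W^{d+1,1}}$ and $\limsup_{b \to 0} \|\mu_b\| \le \|\phi\|_{L^1}$.
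\end{lemma}

\begin{proof}
The function $G_b \ast \phi$ has this form, with $\omega=0$ and total variation $\|\phi\|_{L^1}$.
For $f := \phi - G_b \ast \phi$, we write
\[
f(x) = 2^{\frac d2} \int G_b(x-y) f_y(x) \, dy,
\qquad
f_y(x) := e^{-\frac{|x-y|^2}{4b}} f(x),
\]
and apply Fourier inversion to $f_y$.
This represents $f$ by a measure of total variation $C \int \|\ft{f_y}\|_{L^1} dy$.
The norm $\|\ft g\|_{L^1}$ is invariant under translations and dilations of $g$, and it is $\les \|g\|_{W^{d+1,1}}$.
Substituting $x=y+\sqrt b X$, we get
\[
\int \|\ft{f_y}\|_{L^1} dy
\les \sum_{j=0}^{d+1} \iint e^{-\frac{|X|^2}8} \big| (\nabla^j f)(y+\sqrt b X) \big| \, dX dy
\les \|f\|_{W^{d+1,1}}.
\]
The last norm is at most $2\|\phi\|_{W^{d+1,1}}$ and tends to $0$ as $b \to 0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dom}]
Let $g_a^{(k)}$ denote the iterated terms of the profile $G_a$.
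Let $\lambda_1,\dots,\lambda_k \ge 0$ be the eigenvalues of $q$.
The function $G_a^{\otimes k}$ is invariant under the orthogonal change of variables that diagonalizes $q$.
Hence \eqref{rep} gives
\begin{equation}
g_a^{(k)}(\tau,0) = \tau^n \int \prod_{j=1}^k \big( 4\pi (a+\tau\lambda_j) \big)^{-\frac d2} dm_k(q).
\label{gauss}
\end{equation}
For the same reason,
\[
\big\| e^{i\tau\Delta_q} G_b^{\otimes k} \big\|_{L^\infty} = \prod_{j=1}^k \big| 4\pi (b+i\tau\lambda_j) \big|^{-\frac d2}.
\]
A translation or a modulation of $F$ only translates $|e^{i\tau\Delta_q}F|$, because the symbol of $\Delta_q$ is a real quadratic form.
Applying Lemma \ref{lem:atom} to each factor of $\phi^{\otimes k}$ in \eqref{rep}, we therefore obtain
\[
\|u^{(k)}(i\tau)\|_{L^\infty}
\le \|\mu_b\|^k \tau^n \int \prod_{j=1}^k \big| 4\pi (b+i\tau\lambda_j) \big|^{-\frac d2} dm_k(q).
\]
Let $0<\vartheta<\frac \pi2$ and $a := b \tan\vartheta$.
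Then
\[
|b+i\tau\lambda_j| \ge b \sin\vartheta + \tau\lambda_j \cos\vartheta = (a+\tau\lambda_j) \cos\vartheta.
\]
With \eqref{gauss}, it follows that
\[
\|u^{(k)}(i\tau)\|_{L^\infty} \le \big( \|\mu_b\| (\cos\vartheta)^{-\frac d2} \big)^k g_a^{(k)}(\tau,0)
\]
for all $k$ and $\tau$.
Thus $R_\phi(i\tau) \ge (\cos\vartheta)^{\frac d2} \|\mu_b\|^{-1} R_{G_a}(\tau)$.
The choice $b=1$, $\vartheta=\frac \pi4$ gives \eqref{dom1}, and small $b$ and $\vartheta$ give \eqref{dom2}.
\end{proof}

We now combine Propositions \ref{prop:transfer}, \ref{prop:heat}, and \ref{prop:dom}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replacing $\phi$ by $\phi/M$, we may assume that $M=1$.
By \eqref{dom2} and \eqref{heatR},
\begin{equation}
\limsup_{\tau \to \infty} \big( h(i\tau) + \log\rho(\tau) \big) \le 0.
\label{upper}
\end{equation}
We claim that
\begin{equation}
\lim_{\tau \to \infty} \frac{R(i\tau)}{\rho(\tau)} = 1.
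\label{claim}
\end{equation}

For $\s>0$, set
\[
F_t(\s) := h(it\s) + \log\rho(t) - \ga \log\s.
\]
Since $\rho(t\s)/\rho(t) \to \s^{-\ga}$ as $t \to \infty$, \eqref{upper} shows that
$\limsup_{t \to \infty} F_t(\s) \le 0$ for each $\s$.
We also have
\[
F_t(\s) \le C(1+|\log\s|)
\]
for all $t \gg 1$ and $\s>0$.
This follows from \eqref{upper}, together with $h(it\s) \le h(it)$ when $\s \le 1$, and with $\rho(t) \les \s \rho(t\s)$ when $\s \ge 1$.
On the other hand, $\int_0^\infty \frac{\log\s}{1+\s^2} d\s=0$.
Hence \eqref{transfer} and \eqref{heatR} give
\begin{equation}
\liminf_{t \to \infty} \frac 2\pi \int_0^\infty \frac{F_t(\s)}{1+\s^2} \, d\s
\ge \liminf_{t \to \infty} \big( h(t) + \log\rho(t) \big) \ge 0.
\label{mean}
\end{equation}

If \eqref{claim} fails, then $F_t(1) \le -c$ for some $c>0$ along a sequence $t \to \infty$.
Along this sequence, the monotonicity of $h$ and $0 \le \ga \le \frac 12$ imply that $F_t(\s) \le -\frac c2$ for $e^{-c} \le \s \le 1$.
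By the reverse Fatou lemma, the integrals in \eqref{mean} then have a negative upper limit along the sequence.
This contradiction proves \eqref{claim}.

In particular, $R(i\tau) \to 0$, so $T_\phi(\eps)<\infty$ for all $\eps>0$ by Lemma \ref{lem:radius} (ii).
Parts (i) and (iii) of that lemma show that $T_\phi(\eps) \to \infty$ as $\eps \to 0$.
Furthermore, $R(i\tau) \ge \eps$ for $\tau<T_\phi(\eps)$, and $R(i\tau) \le \eps$ for $\tau=T_\phi(\eps)$.
Since $\rho$ is continuous, \eqref{claim} yields $\rho(T_\phi(\eps))/\eps \to 1$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
(i)
Set $\phi_w := G_1 + w\psi$, and let $B \subset \C$ be any disc centered at $0$.
Each iterated term of $\phi_w$, evaluated at a point, is a polynomial in $w$.
The logarithm of its modulus therefore has the sub-mean value property.
As in the proof of Proposition \ref{prop:transfer}, Lemma \ref{lem:radius} (i) and the reverse Fatou lemma give
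\[
h_{G_1}(i\tau) + \log\rho(\tau)
\le \frac 1{|B|} \int_B \big( h_{\phi_w}(i\tau) + \log\rho(\tau) \big) \, dA(w),
\]
where $dA$ is the area measure.
The left-hand side tends to $0$ as $\tau \to \infty$ by \eqref{claim}.
By \eqref{dom1} and \eqref{heatR}, the integrand is bounded above, uniformly in $w \in B$ and $\tau \gg 1$.
Hence the set of $w \in B$ at which it tends to $-\infty$ along $\tau \in \N$ has measure zero.
By Lemma \ref{lem:radius} (ii), this set contains every $w \in B$ such that $T_{\phi_w}(\eps)=\infty$ for some $\eps>0$.
Since $B$ is arbitrary and $\psi + wG_1 = w\phi_{1/w}$, we obtain (i).

(ii)
If $\|\phi\|_{W^{d+1,1}}$ is small, then $R_\phi(i\tau)>1$ for all $\tau$, by \eqref{dom1} and Proposition \ref{prop:heat}.
We conclude by Lemma \ref{lem:radius} (iii).

(iii)
By Proposition \ref{prop:low}, we have $h_{G_1}(t)>-\infty$ for $t \gg 1$.
By \eqref{transfer}, $R_{G_1}(i\tau)$ is then finite for some $\tau$.
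Lemma \ref{lem:radius} (ii) gives $z \in \C$ with $T_+(zG_1) \le \tau$.
By scaling, the solution with datum $\lambda^{\frac 2{p-1}} z G_1(\lambda x)$ blows up for every $\lambda>0$.
If $p<1+\frac 4d$, this datum tends to $0$ in $H^s$ as $\lambda \to 0$.
\end{proof}

\appendix

\section{Lifespan for the nonlinear heat equation}
\label{app:heat}

Here we prove Proposition \ref{prop:heat}.
The order of the lifespan for \eqref{heat} is known from the work of Lee and Ni \cite{LN92}.
We give a proof because we need the constants.

Let $\phi \ge 0$ with $\int\phi \, dx=1$, and let $z>0$.
All $u^{(k)}(t)$ with $t \ge 0$ are nonnegative.
We begin with two observations.

First, by induction on $n$, the partial sums $\sum_{k \le n} z^k u^{(k)}$ lie below every nonnegative supersolution of the integral form of \eqref{heat} with datum $z\phi$.
If such a supersolution is bounded on $[0,t] \times \R^d$, then $R_\phi(t) \ge z$.
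For $\phi=G_a$, one supersolution is
\begin{equation}
A(t) G_{t+a},
\qquad
A' = \big( 4\pi(t+a) \big)^{-\frac{d(p-1)}2} A^p,
\quad A(0)=z.
\label{super}
\end{equation}
When $p>1+\frac 2d$ and $z$ is small, $A$ is bounded on $[0,\infty)$.
This proves the last assertion of Proposition \ref{prop:heat}.

Second, let $z<R_\phi(T)$.
By Lemma \ref{lem:radius} (iii), $v := \sum_k z^k u^{(k)}$ is a bounded nonnegative classical solution of \eqref{heat} on $[0,T]$.
For $0 \le t'<t \le T$, the function $f(t') := (e^{(t-t')\Delta}v(t'))(0)$ satisfies
$f' = \int G_{t-t'} v^p \, dx \ge f^p$ by Jensen's inequality.
As in \cite{Fuj66,Wei81}, it follows that
\begin{equation}
\big( e^{(t-t')\Delta} v(t') \big)(0) \le \big( (p-1)(t-t') \big)^{-\frac 1{p-1}}.
\label{jensen}
\end{equation}

\subsection{The critical cases}

Let $d(p-1)=2$.
Then
\[
\int G_t^p \, dx = \frac \kappa t,
\qquad
\kappa := \frac 1{4\pi p^{d/2}},
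\]
and $\rho(t)^{p-1} = K/\log t$ with $K := \frac 1{(p-1)\kappa}$.
Below, $\eta>0$ is small and $p' := \frac p{p-1}$.

\begin{proof}[Proof of the first inequality in \eqref{heatR}]
Let $z<R_\phi(T)$, and let $v$ be as above.
Set
\[
P(t',t) := (4\pi t)^{\frac d2} \big( e^{(t-t')\Delta} v(t') \big)(0),
\qquad
H(t) := P(\eta t,t).
\]
Since $\frac d2=\frac 1{p-1}$, \eqref{jensen} gives $H \le C_1$ on $(0,T]$ with an absolute constant $C_1$.
With $\chi(x) := e^{-|x|^2/(4(t-t'))}$, we have
\[
\partial_{t'} P(t',t) = (4\pi t)^{\frac d2} \int G_{t-t'} v(t')^p \, dx \ge \int \chi \, v(t')^p \, dx.
\]
The function $G_{t'}^{p-1}$ is a multiple of $G_{t'/(p-1)}$.
Computing the multiple and using H\"older's inequality, we find
\[
\frac \kappa{t'} P(t',p't') = \int v(t') G_{t'}^{p-1} dx
\le \Big( \int \chi \, v(t')^p dx \Big)^{\frac 1p} \Big( \int \chi^{-\frac 1{p-1}} G_{t'}^p \, dx \Big)^{\frac 1{p'}}.
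\]
For $t' \le \eta t$, the last integral equals $(1+O(\eta))\kappa/t'$.
Also $P(t',p't') \ge H(p't')$, since $P$ is non-decreasing in its first variable.
Therefore
\[
\partial_{t'} P(t',t) \ge \frac{\kappa_\eta}{t'} H(p't')^p,
\qquad \kappa_\eta := (1-C\eta)\kappa,
\]
for $0<t' \le \eta t$.
Choose $t_0=t_0(\eta,\phi)$ such that $P(0,t) \ge w_0 := (1-\eta)z$ for $t \ge t_0$.
Integrating in $t'$, we get
\[
H(t) \ge W(\eta t) \quad \text{for } t_0 \le t \le T,
\qquad
W(t) := w_0 + \kappa_\eta \int_0^t H(t')^p \frac{dt'}{t'}.
\]

Set $w_j := (1+\eta)^j w_0$, and define $t_j$ recursively by
\[
\log \frac{\eta t_{j+1}}{t_j} = \frac \eta{\kappa_\eta w_j^{p-1}}.
\]
We show by induction that $W(\eta t_j) \ge w_j$ as long as $t_j \le T$.
This is clear for $j=0$.
If it holds for $j$, then $H \ge w_j$ on $[t_j,T]$.
When $t_{j+1} \le T$, it follows that
\[
W(\eta t_{j+1}) \ge w_j + \kappa_\eta w_j^p \log \frac{\eta t_{j+1}}{t_j} = w_{j+1}.
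\]
Let $J$ be the first index with $w_J>C_1$.
Then $T<t_J$ and $J \le C_\eta \log(2+z^{-1})$.
Summing the recursion gives
\[
\log T \le (1+C\eta) K z^{1-p} + C_\eta \log(2+z^{-1}).
\]
This holds for all $z<R_\phi(T)$.
Hence $R_\phi(T) \to 0$ as $T \to \infty$, and
$\limsup_{T \to \infty} R_\phi(T)^{p-1} \log T \le (1+C\eta)K$.
It remains to let $\eta \to 0$.
\end{proof}

\begin{proof}[Proof of the second inequality in \eqref{heatR}]
Let $v \ge 0$ be the maximal solution of \eqref{heat} with datum $zG_a$.
By H\"older's inequality,
\[
\|v(t)\|_{L^\infty} \le \|v(0)\|_{L^\infty}
+ C \int_0^t (t-t')^{-\frac 1p} \|v(t')\|_{L^p}^{p-1} \|v(t')\|_{L^\infty} dt'.
\]
Hence $v$ can be continued as long as its $L^p$ norm is bounded.
Set $y(t) := \|v(t)\|_{L^p}/\|G_{t+a}\|_{L^p}$ and $Y(t) := \sup_{[0,t]} y$.
Young's inequality gives
\[
y(t) \le z + \kappa \int_0^t \Big( \frac{t+a}{t-t'} \Big)^{\frac 1p} y(t')^p \frac{dt'}{t'+a}.
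\]
Since $\int_0^1 \big( (1-\s)^{-\frac 1p} - 1 \big) \frac{d\s}\s<\infty$, the substitution $\s=\frac{t'+a}{t+a}$ shows that
\[
Y(t) \le C_2 Y(t)^p + Z(t),
\qquad
Z(t) := z + \kappa \int_0^t Y(t')^p \frac{dt'}{t'+a}.
\]
As long as $C_2 Y^{p-1} \le \eta$, we have $(1-\eta)Y \le Z$, and so
\[
Z(t)^{1-p} \ge z^{1-p} - \frac{\log(1+t/a)}{(1-\eta)^p K}.
\]
The right-hand side is at least $\eta z^{1-p}$ if
\begin{equation}
\log(1+t/a) \le (1-\eta)^{p+1} K z^{1-p}.
\label{range}
\end{equation}
In that case $Y(t) \le C_\eta z$, which strictly improves the condition $C_2 Y^{p-1} \le \eta$ when $z$ is small.
By continuity, for small $z$, the solution exists and is bounded on the whole interval \eqref{range}.
Thus $R_{G_a}(t) \ge z$ on this interval.
We choose $z$ so that equality holds in \eqref{range}, and let $t \to \infty$ and then $\eta \to 0$.
\end{proof}

\subsection{The subcritical case}

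Let $(d,p)=(1,2)$.
With the measures of Lemma \ref{lem:rep}, set
\begin{equation}
c_k := \int \det(4\pi q)^{-\frac 12} dm_k(q),
\qquad
K_* := \Big( \limsup_{k \to \infty} c_k^{1/k} \Big)^{-2}.
\label{Kstar}
\end{equation}
By \eqref{gauss} and monotone convergence, $c_k = \lim_{a \to 0} g_a^{(k)}(1,0)$.
In other words, $c_k$ is the value at $(t,x)=(1,0)$ of the $k$-th iterated term of the Dirac mass.
We use the following universal bound, which is a special case of Theorem 3.1 in \cite{PQS07}.

\begin{theorem}
\label{thm:PQS}
There is an absolute constant $C$ such that every nonnegative classical solution of $\dt v = \partial_x^2 v + v^2$ on $(0,T) \times \R$ satisfies
\[
v(t,x) \le C \big( t^{-1} + (T-t)^{-1} \big).
\]
\end{theorem}

\begin{proof}[Proof of \eqref{heatR} for $(d,p)=(1,2)$]
In \eqref{super}, we have $A(1)^{-1} \ge z^{-1} - \pi^{-\frac 12}$ for every $a>0$.
Hence $\sum_k c_k z^k<\infty$ for $0<z<\sqrt\pi$.
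It follows that $K_* \ge \pi$ and that $m_k$-almost every $q$ is positive definite.
For such $q$, the operator $e^{t\Delta_q}$ is the convolution with a Gaussian of height $t^{-\frac k2}\det(4\pi q)^{-\frac 12}$.
By \eqref{rep} and dominated convergence,
\begin{equation}
0 \le u^{(k)}(t,x) \le c_k t^{\frac k2-1},
\qquad
\lim_{t \to \infty} t^{1-\frac k2} u^{(k)}(t,0) = c_k.
\label{delta}
\end{equation}
The first bound gives $R_\phi(t) \ge (K_*/t)^{\frac 12}$.
For $\phi=G_a$, this is the second inequality in \eqref{heatR}.
Moreover, \eqref{jensen} with $t'=0$ gives $R_\phi(t) (e^{t\Delta}\phi)(0) \le t^{-1}$.
Letting $t \to \infty$, we find that $K_* \le 4\pi$.

Finally, let $r>0$ satisfy $rT^{-\frac 12}<R_\phi(T)$ along a sequence $T \to \infty$, and let $0<\ta<1$.
We apply Theorem \ref{thm:PQS} to the solution $v$ with $z=rT^{-\frac 12}$.
For every $k$, we get
\[
r^k T^{-\frac k2} u^{(k)}(\ta T,0) \le v(\ta T,0) \le C_\ta T^{-1}.
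\]
By \eqref{delta}, the limit along the sequence gives $c_k r^k \ta^{\frac k2-1} \le C_\ta$.
Hence $r^2\ta \le K_*$.
Letting $\ta \to 1$, we obtain the first inequality in \eqref{heatR}.
\end{proof}

\end{document}
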